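\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\ts}{{2^{\#}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Global well-posedness and scattering for the energy-critical nonlinear
Schr\"odinger equations of fourth order without radial symmetry}
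\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $iu_t+\Delta^2u=\pm|u|^{\frac8{d-4}}u$ in every dimension $d\ge5$,
with no symmetry and no assumption of finite mass. In the focusing case, all
data in $\dot H^2(\R^d)$ whose energy and kinetic energy lie below those of the
ground state $W$ generate global scattering solutions. This follows from a
spacetime bound for solutions whose directional kinetic energy stays below
$\|\Delta W\|_2^2$; for radial solutions that bound is the theorem of Miao, Xu
and Zhao. In the defocusing case we prove scattering for all data in
$\dot H^2(\R^d)$, including the remaining dimensions $d=5,6,7$.
\end{abstract}

\begin{center}
\begin{minipage}{125mm}
{\small{\bf Key Words:} Energy-critical, Non-radial, Fourth order Schr\"odinger
equations, Ground state, Morawetz inequality, Scattering.}\\
{\small{\bf AMS Classification:} 35Q55, 35B40, 35B45.}
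\end{minipage}
\end{center}

\section{Introduction}

Schr\"odinger equations with fourth order dispersion go back to the work of
Karpman \cite{Ka} and of Karpman and Shagalov \cite{KS} in nonlinear optics. This
paper concerns the energy-critical model
\begin{equation}\label{eq}
iu_t+\Delta^2u=\mu F(u),\qquad F(u)=|u|^{\frac8{d-4}}u,\qquad
u(0)=u_0\in\dot H^2(\R^d),\quad d\ge5,
\end{equation}
which is focusing for $\mu=1$ and defocusing for $\mu=-1$. With
$\ts=\frac{2d}{d-4}$, its energy is
\[
E(u)=\frac12\|\Delta u\|_2^2-\frac{\mu}{\ts}\|u\|_{\ts}^{\ts}.
\]
A \emph{solution} on an interval $I$ is a function $u\in C(I;\dot H^2)$ that
satisfies Duhamel's formula and whose scattering size
\[
S_J(u):=\int_J\int_{\R^d}|u(t,x)|^{\frac{2(d+4)}{d-4}}\,dx\,dt
\]
is finite for all compact $J\subset I$. It \emph{scatters} forward in time if
$\sup I=\infty$ and $e^{-it\Delta^2}u(t)$ converges in $\dot H^2$ as
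$t\to\infty$. The local theory is due to Pausader \cite{Pa07}; see also
\cite[Section 1]{MXZ}.

\begin{theorem}[Local theory, \cite{Pa07}]\label{local}
Let $d\ge5$ and $\mu=\pm1$.
\begin{enumerate}
\item Each $u_0\in\dot H^2$ generates a unique maximal solution $u$. Its lifespan
$I$ is open and its energy is conserved. On compact subintervals,
$\Delta u\in L^4_tL_x^{2d/(d-2)}$, and $u$ depends continuously on $u_0$ in
$C_t\dot H^2_x\cap L_{t,x}^{2(d+4)/(d-4)}$.
\item If $S_{[0,\sup I)}(u)<\infty$, then $\sup I=\infty$ and $u$ scatters forward.
Every element of $\dot H^2$ is the forward scattering state of a unique solution.
The same holds backward in time.
\item If $\|\Delta u_0\|_2$ is small, then $I=\R$ and
$\sup_t\|\Delta u(t)\|_2^2+S_\R(u)\lesssim\|\Delta u_0\|_2^2$.
\end{enumerate}
\end{theorem}

The focusing equation has the stationary solution
\[
W(x)=\Big(\frac{(d(d-4)(d^2-4))^{1/4}}{1+|x|^2}\Big)^{\frac{d-4}2},
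\]
which does not scatter. Miao, Xu and Zhao made the following conjecture.

\begin{conjecture}[\cite{MXZ}]\label{conj}
Let $\mu=1$ and let $u$ be a solution on $I$ with
$E_*:=\sup_{t\in I}\|\Delta u(t)\|_2<\|\Delta W\|_2$. Then $S_I(u)\le C(E_*)$.
\end{conjecture}

They proved it for radial solutions. As a consequence, radial data with
\begin{equation}\label{below}
E(u_0)<E(W),\qquad\|\Delta u_0\|_2<\|\Delta W\|_2
\end{equation}
scatter, which was shown independently by Pausader \cite{Pa09a}. To our
knowledge, scattering under \eqref{below} for general data was not known in any
dimension. The defocusing problem was solved for radial data in \cite{Pa07}, and
for general data when $d=8$ by Pausader \cite{Pa09b} and when $d\ge9$ by Miao, Xu
and Zhao \cite{MXZ11}.

For the focusing energy-critical equation of second order, the radial theorem of
Kenig and Merle \cite{KM06} was extended to general data by Killip and Visan
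\cite{KV} for $d\ge5$, by Dodson \cite{Do} for $d=4$, and by Su and Zhao \cite{SZ}
for $d=3$. A basic difference is that \eqref{eq} has no Galilean symmetry. A
substitute is the virial identity in directions orthogonal to the momentum, used
by Pausader \cite{Pa10} for the beam equation; see also \cite{PS}. Inui, Komada
and Nishimura \cite{IKN} recently proved that the corresponding functional is
positive below the ground state for focusing fourth order equations with critical
regularity $\frac12\le s_c<2$. They deduced scattering for non-radial $H^2$ data
in that range, improving on Komada \cite{Ko}. Their argument uses finite mass and
momentum, and a fixed frequency scale. None of these is available a priori for
\eqref{eq}. In fact $W\notin L^2$ for $d\le8$, and $W\notin\dot H^{1/2}$ for
$d\le7$.

To state our results, define for $f\in\dot H^2$ and a unit vector $e\in\R^d$
\begin{gather*}
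X_e(f):=d\,\|\nabla\partial_ef\|_2^2,\qquad
Y_e(f):=\frac d{d-1}\big(\|\Delta f\|_2^2-\|\nabla\partial_ef\|_2^2\big),\\
\Lambda(f):=\max_{|e|=1}X_e(f)^{\frac14}Y_e(f)^{\frac34}.
\end{gather*}
We call $\Lambda$ the \emph{directional kinetic energy}. If $f$ is radial, then
$X_e(f)=Y_e(f)=\Lambda(f)=\|\Delta f\|_2^2$.

\begin{theorem}[Spacetime bounds]\label{main}
Let $d\ge5$, $\mu=1$, and let $u$ be any solution of \eqref{eq} on $I$ with
\[
\Lambda_*:=\sup_{t\in I}\Lambda(u(t))<\|\Delta W\|_2^2.
\]
Then $S_I(u)\le C(\Lambda_*)<\infty$.
\end{theorem}

For radial $u$ this is the main theorem of \cite{MXZ}. The constant
$\|\Delta W\|_2^2=\Lambda(W)$ cannot be increased. Condition \eqref{below} implies
the hypothesis, so we obtain the sharp threshold for general data.

\begin{corollary}\label{corE}
Let $d\ge5$, $\mu=1$, and let $u_0\in\dot H^2(\R^d)$ satisfy \eqref{below}. Then the
solution is global, $S_\R(u)\le C(E(u_0))$, and $u$ scatters in both time
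directions.
\end{corollary}

\begin{corollary}\label{corK}
Let $d\ge5$. Conjecture \ref{conj} holds for every solution that satisfies one of
the following conditions:
\begin{enumerate}
\item $E(u)\le E(W)$;
\item $E_*^2<\kappa_d\|\Delta W\|_2^2$, where
$\kappa_d:=\frac4d\big(\frac{d-1}3\big)^{3/4}$ (so $\kappa_5>0.99$ and
$\kappa_8>0.94$);
\item $u$ is invariant under a subgroup of $O(d)$ that acts irreducibly on $\R^d$.
\end{enumerate}
\end{corollary}

We do not prove Conjecture \ref{conj} in full. It remains open for solutions with
$E(u)>E(W)$ and $\Lambda_*\ge\|\Delta W\|_2^2$. Remark \ref{limit} shows where the
method stops. In the defocusing case there is no restriction.

\begin{theorem}\label{defoc}
Let $d\ge5$ and $\mu=-1$. Every $u_0\in\dot H^2(\R^d)$ generates a global solution
of \eqref{eq}. It obeys $S_\R(u)\le C(E(u_0))$ and scatters in both time
directions.
\end{theorem}

Following \cite{KM06,KV,MXZ}, we reduce the problem to an almost periodic solution
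whose frequency scale is bounded below. We exclude that solution by a Morawetz
inequality of Lin--Strauss type \cite{LS} with a \emph{fixed} center, so that no
conservation of momentum is needed. The Hessian of $|x|$ sees only the directions
orthogonal to $x$, and in those directions the virial functional is positive when
$\Lambda<\|\Delta W\|_2^2$. The inequality requires a bound in $\dot H^{1/2}$. For
$d\ge8$ this comes from the double Duhamel argument. For $d=5,6,7$ that argument
only gives the decay of $W$, which is too weak. There we use a frequency-truncated
Morawetz inequality to limit the time the solution can spend in any one region,
and we insert this information into the double Duhamel formula. Each repetition
gains a fixed power at low frequencies.

Several ingredients have close predecessors. Positivity in transverse directions
is the key point of \cite{IKN}. Su and Zhao \cite{SZ} prove coercivity of an
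interaction functional for the second order equation by a directional dilation,
by freezing the weight on the concentration region, and by a weighted Sobolev
inequality outside it; Lemma \ref{aniso} and Proposition \ref{coercive} follow the
same pattern. Fourth order Morawetz estimates with the weight $|x|$ go back to
Levandosky and Strauss \cite{LeS}; see also \cite{Pa07}. The Lin--Strauss
inequality was applied to non-radial minimal solutions of defocusing equations in
\cite{KM10,Mu}. Section 7 adapts the decay arguments of \cite{KV,MXZ11}.

Section 2 fixes notation, and Section 3 contains the variational estimates.
Sections 4--6 carry out the reduction to almost periodic solutions. Their decay is
proved in Section 7 and the Morawetz inequality in Section 8. Section 9 excludes
them and proves the theorems.

\section{Notations}

Throughout, $p=\frac{d+4}{d-4}=\ts-1$ and $K_W=\|\Delta W\|_2^2$. We write
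$\langle f,g\rangle=\int f\bar g$. The subscripts $j,k,l$ on functions denote
partial derivatives, and repeated ones are summed. From Section 4 on, implicit
constants may depend on the almost periodic solution under consideration. The
group $G$ consists of the isometries of $\dot H^2$ given by
\[
g_{N,x_0}f(x)=N^{\frac{d-4}2}f(N(x-x_0)),\qquad N>0,\quad x_0\in\R^d.
\]
It preserves $X_e$, $Y_e$ and the $L^\ts$ norm, and
$e^{it\Delta^2}g_{N,x_0}=g_{N,x_0}e^{iN^4t\Delta^2}$.

For dyadic $N$, let $P_N$, $P_{\le N}$, $P_{>N}$ be the usual smooth
Littlewood--Paley operators, and put $u_N=P_Nu$, and so on. We use the inequalities
of Bernstein and Sobolev freely, as well as Hardy's inequality
\[
\big\||x-x_0|^{-1}\nabla f\big\|_2+\big\||x-x_0|^{-2}f\big\|_2\lesssim\|\Delta f\|_2 .
\]
Fix $\chi\in C_c^\infty(\R^d\setminus\{0\})$ and let $K_N(t,x)$ be the kernel of
$\chi(-i\nabla/N)e^{it\Delta^2}$. The Hessian of $|\xi|^4$ is nondegenerate for
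$\xi\ne0$. So stationary phase, and integration by parts when $N|x|\gg\lambda$,
give (cf.\ \cite{BKS})
\begin{equation}\label{kernel}
|K_N(t,x)|\lesssim N^d\lambda^{-\frac d2}\min\Big\{1,\frac\lambda{N|x|}\Big\},
\qquad\lambda:=1+N^4|t|.
\end{equation}
Interpolation with the $L^2$ bound yields
\begin{equation}\label{disp}
\|K_N(t)*f\|_{q'}\lesssim\big(N^d\lambda^{-\frac d2}\big)^{\frac2q-1}\|f\|_q,
\qquad1\le q\le2.
\end{equation}

\section{Ground state}

In this section $\mu=1$. The function $W$ is an extremizer of the Sobolev
inequality (see \cite{EFJ} and \cite[Section 3]{MXZ}). Thus
\begin{equation}\label{sob}
\|f\|_\ts^\ts\le K_W^{-\frac4{d-4}}\|\Delta f\|_2^\ts,\qquad E(W)=\frac2dK_W.
\end{equation}
We have $X_e+(d-1)Y_e=d\|\Delta f\|_2^2$, and the mean of $X_e$ over the unit sphere
is $\|\Delta f\|_2^2$. So $X_e=Y_e=\|\Delta f\|_2^2$ for some $e$. Maximizing
$X^{1/4}Y^{3/4}$ under the linear constraint, we get
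\begin{equation}\label{equiv}
\|\Delta f\|_2^2\le\Lambda(f)\le\kappa_d^{-1}\|\Delta f\|_2^2.
\end{equation}
Since $X_e$ and $Y_e$ are nonnegative quadratic forms given by Fourier multipliers,
$\Lambda$ is weakly lower semicontinuous and invariant under $e^{it\Delta^2}$.

\begin{lemma}[Transverse Sobolev inequality]\label{aniso}
For all $f\in\dot H^2$ and all unit vectors $e$,
\[
\|f\|_\ts^\ts\le\Big(\frac{\Lambda(f)}{K_W}\Big)^{\frac4{d-4}}Y_e(f).
\]
\end{lemma}

\begin{proof}
We may assume $f\ne0$ and $e=(1,0,\dots,0)$. Let $f^s(x)=f(sx_1,x')$. Since
$(s^2\xi_1^2+|\xi'|^2)^2\le|\xi|^2(s^4\xi_1^2+|\xi'|^2)$,
\[
\|\Delta f^s\|_2^2\le\frac{s^4X_e+(d-1)Y_e}{sd},\qquad
\|f^s\|_\ts^\ts=s^{-1}\|f\|_\ts^\ts.
\]
Choose $s^4=Y_e/X_e$ and apply \eqref{sob} to $f^s$. This gives
\[
\|f\|_\ts^\ts\le K_W^{-\frac4{d-4}}s^{-\frac4{d-4}}Y_e^{\frac d{d-4}}
=\Big(\frac{X_eY_e^3}{K_W^4}\Big)^{\frac1{d-4}}Y_e.\qedhere
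\]
\end{proof}

\begin{lemma}[Energy trapping]\label{trap}
\begin{enumerate}
\item If $\Lambda(f)\le K_W$, then $\Lambda(f)\le\frac d2E(f)=\frac{E(f)}{E(W)}K_W$.
\item If $\|\Delta f\|_2^2\le K_W$ and $E(f)\le E(W)$, then $\Lambda(f)\le K_W$.
\item If $E_*^2<K_W$, then
$\sup\{\Lambda(f):\|\Delta f\|_2\le E_*,\ E(f)\le E(W)\}<K_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Lambda(f)\le K_W$, Lemma \ref{aniso} gives $\|f\|_\ts^\ts\le Y_e$ for every
$e$. Hence
\begin{equation}\label{amgm}
\frac d2E(f)=\frac{X_e+3Y_e}4+\frac{d-4}4\big(Y_e-\|f\|_\ts^\ts\big)
\ge\frac{X_e+3Y_e}4\ge X_e^{\frac14}Y_e^{\frac34},
\end{equation}
which proves (1).

For (2), let $f\neq0$. By \eqref{sob}, $\|f\|_\ts^\ts\le\|\Delta f\|_2^2$, so
$s\mapsto E(sf)$ is strictly increasing on $[0,1]$. Thus $E(sf)<E(W)$ for $0<s<1$,
and (1) shows that $s^2\Lambda(f)\ne K_W$ for these $s$. So $\Lambda(f)\le K_W$.

If (3) failed, then by (2) there would be admissible $f_n$ and directions $e_n$ with
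$X_{e_n}^{1/4}Y_{e_n}^{3/4}\to K_W$. By \eqref{amgm},
$\frac14(X_{e_n}+3Y_{e_n})\to K_W$ as well. This forces $X_{e_n},Y_{e_n}\to K_W$,
hence $\|\Delta f_n\|_2^2\to K_W$, a contradiction.
\end{proof}

\begin{remark}\label{limit}
Our rigidity argument needs $\|f\|_\ts^\ts<Y_e(f)$ for all $e$. This does not follow
from $\|\Delta f\|_2^2<K_W$. Take $f=cW((1+\varepsilon)x_1,x')$ with $c$ chosen so
that $\|\Delta f\|_2^2=(1-\varepsilon^2)K_W$. By extremality of $W$,
$\|f\|_\ts^\ts=K_W+O(\varepsilon^2)$. But in the direction of $x_1$ one has
$Y_e(f)=K_W-c_d\varepsilon+O(\varepsilon^2)$ with $c_d>0$.
\end{remark}

\section{Almost periodic solutions}

\begin{definition}
A maximal solution $u$ with lifespan $I$ is \emph{almost periodic} if
\[
u(t)=g_{N(t),x(t)}f_t\qquad(t\in I),
\]
where the closure $\cK$ of $\{f_t:t\in I\}$ is a compact subset of
$\dot H^2\setminus\{0\}$.
\end{definition}

If $f_n\in\cK$ and $|\log N_n|+|x_n|\to\infty$, then $g_{N_n,x_n}f_n$ tends weakly to
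zero while its norm stays bounded below. Consequently,
\begin{equation}\label{proper}
\{g_{N_n,x_n}f_n\}\text{ precompact}\quad\Longrightarrow\quad
\sup_n\big(|\log N_n|+|x_n|\big)<\infty.
\end{equation}
In particular $G\cK$ is closed. By continuous dependence, every element of $\cK$
therefore generates an almost periodic solution with values in $G\cK$.

\begin{lemma}[Local constancy]\label{const}
Suppose that all solutions with data in $\cK$ exist on $[-T,T]$; this is true for
some $T>0$. If $t_0\in I$ and $|t-t_0|\le TN(t_0)^{-4}$, then $t\in I$ and
\[
N(t)\sim_TN(t_0),\qquad|x(t)-x(t_0)|\lesssim_TN(t_0)^{-1}.
\]
In particular, $N(t)\to\infty$ at a finite endpoint of $I$.
\end{lemma}

\begin{proof}
The existence of $T$ follows from Theorem \ref{local} and compactness. The image of
$[-T,T]\times\cK$ under the flow is compact, and it contains
\[
g_{N(t_0),x(t_0)}^{-1}u(t)=g_{N(t)/N(t_0),\,N(t_0)(x(t)-x(t_0))}f_t.
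\]
Now apply \eqref{proper}.
\end{proof}

The next formula is standard for almost periodic solutions; see \cite{KTV,KV}.

\begin{lemma}[Reduced Duhamel formula]\label{nowaste}
As improper integrals converging weakly in $\dot H^2$,
\begin{equation}\label{duh}
u(t)=i\mu\int_t^{\sup I}e^{i(t-s)\Delta^2}F(u(s))\,ds
=-i\mu\int_{\inf I}^te^{i(t-s)\Delta^2}F(u(s))\,ds.
\end{equation}
\end{lemma}

\begin{proof}
We must show that $e^{-it\Delta^2}u(t)\rightharpoonup0$ at each endpoint of $I$. By
compactness of $\cK$ and density, it suffices to show that
$\langle g_{N(t),x(t)}f,e^{it\Delta^2}\phi\rangle\to0$ when
$\hat f,\hat\phi\in C_c^\infty(\R^d\setminus\{0\})$. This pairing vanishes unless
$N(t)\sim1$, which settles the case of a finite endpoint. When $N(t)\sim1$ it is
$O(|t|^{-d/2})$ by \eqref{kernel}.
\end{proof}

\begin{proposition}[No finite-time blowup]\label{global}
Every almost periodic solution is global.
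\end{proposition}

\begin{proof}
Suppose $T=\sup I<\infty$. Since $F(u)\in L^\infty_tL_x^{2d/(d+4)}$, \eqref{duh} and
Bernstein's inequality give $\|u_{\le N}(t)\|_2\lesssim N^2(T-t)$. Also
$\|u_{>N}(t)\|_2\lesssim N^{-2}$. Hence $\|u(t)\|_2\lesssim(T-t)^{1/2}$. Moreover
$u\in C_tH^2\cap C^1_tH^{-2}$, so the mass is conserved. Therefore $u=0$, a
contradiction. The other endpoint is treated in the same way.
\end{proof}

\begin{proposition}\label{lower}
If $u$ is almost periodic, then there is a global almost periodic solution with
values in $G\cK$ and with $N(t)\ge1$ for all $t\in\R$.
\end{proposition}

\begin{proof}
By Proposition \ref{global}, Lemma \ref{const} holds for every $T$. Suppose that, for
some $T$, each $t_0$ admits a $t_1$ with $N(t_1)\le\frac12N(t_0)$ and
$|t_1-t_0|\le TN(t_1)^{-4}$. Iterating, we find $t_k$ with $N(t_0)\ge2^kN(t_k)$ and
$|t_k-t_0|\le2TN(t_k)^{-4}$. This contradicts Lemma \ref{const} for large $k$.

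So for each $n$ there is a $t_n$ such that no $t$ satisfies both
$N(t)\le\frac12N(t_n)$ and $|t-t_n|\le nN(t)^{-4}$. In particular
$N(t)>\frac12N(t_n)$ whenever $|t-t_n|\le nN(t_n)^{-4}$. Along a subsequence
$f_{t_n}\to f\in\cK$. By continuous dependence and \eqref{proper}, the solution with
data $f$ has a frequency scale that is at least $\frac12$ at all times. It remains
to rescale.
\end{proof}

\section{Concentration compactness}

We quote the profile decomposition from \cite{MXZ}. The linear part is Theorem 5.1
and Lemma 5.5 there (numbering of the arXiv version). The nonlinear part is
established in the proof of Proposition 6.2 there, from the stability theory of
\cite{Pa07}. Neither part uses symmetry or the sign of $\mu$; see also
\cite{MXZ11}.

\begin{theorem}[Profile decomposition, \cite{MXZ}]\label{profile}
Let $u_n$ be maximal solutions with $u_n(0)$ bounded in $\dot H^2$. Along a
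subsequence there are $\phi^j\in\dot H^2$ with $\sum_j\|\Delta\phi^j\|_2^2<\infty$,
elements $g^j_n=g_{N^j_n,x^j_n}$ of $G$, and times $t^j_n$ with $t_n^j\equiv0$ or
$t^j_n\to\pm\infty$, such that the following hold.
\begin{enumerate}
\item With $h^j_n=g^j_ne^{it^j_n\Delta^2}$, we have
$u_n(0)=\sum_{j\le J}h^j_n\phi^j+w^J_n$ for every $J$. Moreover
$(h^j_n)^{-1}w^J_n\rightharpoonup0$ for $j\le J$, and
$(h^j_n)^{-1}h^k_n\psi\rightharpoonup0$ for $j\ne k$ and $\psi\in\dot H^2$.
\item Let $v^j$ be the maximal solution with
$v^j(t^j_n)-e^{it^j_n\Delta^2}\phi^j\to0$ in $\dot H^2$, and put
\[
v^j_n(t)=g^j_nv^j(\sigma^j_n(t)),\qquad\sigma^j_n(t)=t^j_n+(N^j_n)^4t.
\]
If $\tau_n\ge0$ and $\limsup_nS_{[0,\tau_n]}(v^j_n)<\infty$ for every $j$, then
$\limsup_nS_{[0,\tau_n]}(u_n)<\infty$ and
\[
\lim_{J\to\infty}\limsup_{n\to\infty}\ \sup_{0\le t\le\tau_n}
\Big\|u_n(t)-\sum_{j\le J}v^j_n(t)-e^{it\Delta^2}w^J_n\Big\|_{\dot H^2}=0.
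\]
The same holds for negative times, and along further subsequences.
\end{enumerate}
\end{theorem}

Here the scattering size on a compact interval that is not contained in the
lifespan is understood to be infinite.

\begin{lemma}\label{decouple}
In the setting of Theorem \ref{profile}(2), let $s_n\in[0,\tau_n]$. Along a
subsequence, $e^{-i\sigma^j_n(s_n)\Delta^2}v^j(\sigma^j_n(s_n))$ converges in
$\dot H^2$ to some $\psi^j$ for each $j$. Furthermore,
\begin{gather}
(h^j_n)^{-1}e^{-is_n\Delta^2}u_n(s_n)\rightharpoonup\psi^j,\label{weak}\\
\limsup_{J\to\infty}\Big(\sum_{j\le J}\|\Delta\psi^j\|_2^2
+\liminf_{n\to\infty}\|\Delta w^J_n\|_2^2\Big)
\le\limsup_{n\to\infty}\|\Delta u_n(s_n)\|_2^2.\label{pyth}
\end{gather}
\end{lemma}

\begin{proof}
Because $S_{[0,\tau_n]}(v^j_n)$ is bounded, $\sigma^j_n(s_n)$ can accumulate only
inside the lifespan of $v^j$, or at an infinite endpoint where $v^j$ scatters. A
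diagonal argument gives the limits $\psi^j$. Then
\[
e^{-is_n\Delta^2}u_n(s_n)=\sum_{j\le J}h^j_n\psi^j+w^J_n+r^J_n,\qquad
\lim_{J\to\infty}\limsup_{n\to\infty}\|r^J_n\|_{\dot H^2}=0.
\]
Both claims follow from the weak convergence in Theorem \ref{profile}(1).
\end{proof}

\section{Reduction to almost periodic solutions}

We run the argument of \cite{KV,MXZ} inside a constrained class.

\begin{theorem}\label{reduction}
Let $\cC\subset\dot H^2$ be bounded, weakly closed, and invariant under $G$ and
$e^{it\Delta^2}$. Suppose that $S_I(u)$ is unbounded over the solutions
$u:I\to\cC$. Then there is a global almost periodic solution with $\cK\subset\cC$
and $N(t)\ge1$.
\end{theorem}

Let $L(\alpha)$ be the supremum of $S_I(u)$ over the solutions $u:I\to\cC$ with
$\sup_I\|\Delta u\|_2^2\le\alpha$. Put $E_c=\sup\{\alpha:L(\alpha)<\infty\}$. Under
the hypothesis of the theorem, $0<E_c<\infty$.

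\begin{proposition}[Palais--Smale condition]\label{PS}
Let $u_n:[-a_n,b_n]\to\cC$ be solutions with
$\limsup_n\sup_t\|\Delta u_n(t)\|_2^2\le E_c$, and suppose that $S_{[-a_n,0]}(u_n)$
and $S_{[0,b_n]}(u_n)$ tend to infinity. Then a subsequence of $u_n(0)$ converges
modulo $G$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{profile}. By the small data theory, $S_\R(v^j)\le\frac12$ for all
but finitely many $j$. For $m\in\mathbb N$, let $\tau^m_n$ be the largest
$\tau\in[0,b_n]$ such that $S_{[0,\tau]}(v^j_n)\le m$ for all $j$. Theorem
\ref{profile}(2) shows that $\tau^m_n<b_n$ for large $n$. Then
$S_{[0,\tau^m_n]}(v^j_n)=m$ for one of the finitely many large profiles. One index,
say $j=1$, has this property for infinitely many $m$, and for each of these $m$
along infinitely many $n$.

It follows that $t^1:=\lim_nt^1_n\in\{0,-\infty\}$, and that $S_{I^1}(v^1)=\infty$,
where $I^1$ is the part of the lifespan of $v^1$ to the right of $t^1$. Fix
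$s\in I^1$, and take one of the above $m$ with $m>S_{(t^1,s)}(v^1)$. Along a
subsequence, $s=\sigma^1_n(s_n)$ with $s_n\in[0,\tau^m_n]$. Lemma \ref{decouple}
applies, with $\psi^1=e^{-is\Delta^2}v^1(s)$. By \eqref{weak} and the assumptions on
$\cC$, we get $v^1(s)\in\cC$. This holds for all $s\in I^1$, so the definition of
$E_c$ gives
\[
\sup_{s\in I^1}\|\Delta v^1(s)\|_2^2\ge E_c.
\]
Now use \eqref{pyth} for times $s$ that approach this supremum. We have
$\|\Delta\psi^j\|_2\ge\inf_t\|\Delta v^j(t)\|_2$, and by the small data theory this
infimum is positive unless $v^j=0$. Hence $v^j=0$ for $j\ge2$. Then $w^J_n=w^1_n$
for all $J$, and \eqref{pyth} shows that $w^1_n\to0$ along a subsequence.

If $t^1_n\to-\infty$, then $S_{(-\infty,0]}(v^1_n)\to0$, and Theorem \ref{profile}(2)
would bound $S_{[-a_n,0]}(u_n)$. So $t^1_n\equiv0$ and
$(g^1_n)^{-1}u_n(0)\to\phi^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
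Choose solutions $u_n$ with values in $\cC$, defined on compact intervals, with
$\|\Delta u_n\|_2^2\le E_c+\frac1n$ and scattering size tending to infinity.
Translate time so that $t=0$ splits this size equally. By Proposition \ref{PS}, we
may apply symmetries so that $u_n(0)\to u_0$. Let $u$ be the maximal solution with
data $u_0$.

By Theorem \ref{profile}(2) with a single profile, $u$ has infinite scattering size
in both time directions. By continuous dependence, each compact subinterval of its
lifespan lies in the domain of $u_n$ for large $n$. Hence $u(t)\in\cC$ and
$\|\Delta u(t)\|_2^2\le E_c$ throughout the lifespan. Proposition \ref{PS} now
applies to any sequence of time translates of $u$, so the orbit of $u$ is precompact
modulo $G$. It stays away from zero by the small data theory. Thus $u$ is almost
periodic, and Proposition \ref{lower} completes the proof.
\end{proof}

\section{Additional decay}

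In this section $u$ is a global almost periodic solution with $N(t)\ge1$, and
$\mu=\pm1$. Compactness of $\cK$ gives
\begin{equation}\label{lowsmall}
\lim_{N\to0}\ \sup_t\|\Delta u_{\le N}(t)\|_2=0.
\end{equation}
Pair the two formulas in \eqref{duh} and take the two weak limits one after the
other. This gives the double Duhamel inequality
\begin{equation}\label{double}
\|u_N(t_0)\|_2^2\le\int_{t_0}^\infty\int_{-\infty}^{t_0}
\big|\big\langle F(u(t)),P_N^2e^{i(t-s)\Delta^2}F(u(s))\big\rangle\big|\,ds\,dt.
\end{equation}

\begin{proposition}\label{decay}
For $N\le1$,
\begin{equation}\label{Wdecay}
\|u_N\|_{L^\infty_tL^2_x}\lesssim N^{\min\{0,\frac d2-4\}}.
\end{equation}
Moreover $u\in L^\infty_tL^s_x$ for $\max\{2,\frac d{d-4}\}<s\le\ts$. In particular,
$F(u)\in L^\infty_tL^1_x$ if $d\le7$.
\end{proposition}

\begin{proof}
\emph{Step 1: a first gain.} Let $r=\frac{2d}{d-3}$ and
$\beta_N=N^{1/2}\|u_N\|_{L^\infty_tL^r_x}$. By Bernstein's inequality and
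\eqref{lowsmall}, $\beta_N$ is bounded and tends to zero as $N\to0$. Since
$\int_0^\infty N^3(1+N^4t)^{-3/2}dt\lesssim N^{-1}$, \eqref{duh} and \eqref{disp} give
\[
\beta_N\lesssim N^{-\frac12}\|P_NF(u)\|_{L^\infty_tL_x^{r'}}.
\]
Split $F(u)=F_1+F_2$ with $|F_1|\lesssim|u_{\le N}|^p$ and
$|F_2|\lesssim|u_{>N}|^p$. With $q=\frac{2d}{d+5}\ge1$, Bernstein's inequality gives
\[
\|P_NF(u)\|_{r'}\lesssim\|u_{\le N}\|_{pr'}^p+N\|u_{>N}\|_{pq}^p.
\]
We have $\frac d{pr'}=\frac{d-4}2-\frac1{2p}$ and
$\frac d{pq}=\frac{d-4}2+\frac1{2p}$, so both $pr'$ and $pq$ exceed $r$. Hence
$\|u_M\|_{pr'}\lesssim M^{1/(2p)}\beta_M$ and
$\|u_M\|_{pq}\lesssim M^{-1/(2p)}\beta_M$. It follows that
\[
\beta_N\lesssim\Big(\sum_M\delta(M,N)^{\frac1{2p}}\beta_M\Big)^p,\qquad
\delta(M,N):=\min\Big\{\frac MN,\frac NM\Big\}.
\]
Put $c_N=\sup_M\delta(M,N)^{1/(4p)}\beta_M$. Then $\beta_N\lesssim c_N^p$, and
$c_N\to0$ as $N\to0$. Since $p>1$, there is an $N_0$ with $\beta_M\le\frac12c_M$ for
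$M\le N_0$. As $\delta(M,N)^{1/(4p)}c_M\le c_N$, we obtain for $N\le N_0$
\[
c_N\le\max\big\{\tfrac12c_N,\ C(N/N_0)^{\frac1{4p}}\big\}.
\]
Hence $\beta_N\lesssim N^{1/4}$.

For $0<\sigma<2$, let $H(\sigma)$ be the statement that $u\in L^\infty_tL^s_x$ for
$\frac ds=\frac{d-4}2+\sigma$. Note that $u_{>1}$ is bounded in $L^2\cap L^\ts$. So
summing over $N\le1$ with Bernstein's inequality gives $H(\sigma)$ for
$\sigma<\frac14$.

\emph{Step 2: iteration.} Let $\sigma_*=\min\{2,\frac{d-4}2\}$. Assume $H(\sigma)$, and
put $\sigma'=\min\{p\sigma,\sigma_*\}$. Then $F(u)\in L^\infty_tL^q_x$ for
$\frac dq=\frac{d+4}2+\sigma'$, and $q\ge1$. By \eqref{double} and \eqref{disp},
\[
\|u_N(t_0)\|_2^2\lesssim\int_{t_0}^\infty\int_{-\infty}^{t_0}
\frac{N^{4+2\sigma'}}{(1+N^4(t-s))^{2+\sigma'}}\,ds\,dt\lesssim N^{2\sigma'-4}.
\]
By Bernstein's inequality, $H(\sigma'')$ follows for every $\sigma''<\sigma'$. Since
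$p>1$, finitely many repetitions lead to $\sigma'=\sigma_*$. This proves
\eqref{Wdecay} and the stated range of $s$. For $d\le7$ that range contains $s=p$.
\end{proof}

\section{Morawetz inequality}

Fix a nonnegative $\varphi\in C_c^\infty(\{|x|<1\})$ with integral one. For $R\ge1$,
let $\varphi_R=R^{-d}\varphi(\cdot/R)$ and $a=|\cdot|*\varphi_R$. Uniformly in $R$,
\begin{equation}\label{weight}
|\nabla^ka(x)|\lesssim_k(R+|x|)^{1-k}\quad(k\ge1),\qquad
\Delta a(x)\sim(R+|x|)^{-1}.
\end{equation}
Let $A=\nabla a\cdot\nabla+\frac12\Delta a$, which is antisymmetric. Define
\begin{align*}
\cM(f)&=\im\langle f,Af\rangle,\qquad\qquad\cP(f)=\frac4d\int\Delta a\,|f|^\ts\,dx,\\
\cB(f)&=\int\Big(4a_{jk}f_{jl}\bar f_{kl}-2(\Delta a)_{jk}f_j\bar f_k
-\Delta^2a\,|\nabla f|^2+\tfrac12\Delta^3a\,|f|^2\Big)dx.
\end{align*}
Both $\cB$ and $\cP$ are continuous on $\dot H^2$. By Hardy's inequality, $A$ maps
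$\dot H^1$ to $L^2$. Duality and interpolation then give
\begin{equation}\label{half}
|\langle f,Ag\rangle|\lesssim\|f\|_{\dot H^{1/2}}\|g\|_{\dot H^{1/2}}.
\end{equation}
We have $[\Delta,A]f=2\partial_j(a_{jk}f_k)+\frac12\Delta^2a\,f$. Integration by parts
gives the usual identities (cf.\ \cite{Pa07,BL})
\begin{equation}\label{ibp}
2\re\langle\Delta^2f,Af\rangle=2\re\langle\Delta f,[\Delta,A]f\rangle=\cB(f),\qquad
2\re\langle F(f),Af\rangle=\cP(f).
\end{equation}
The first holds for $f\in H^4$, and the second for $f\in W^{1,\ts}$.

\begin{lemma}[Morawetz identity]\label{identity}
Let $u$ be a solution on $[t_1,t_2]$ and let $w=u_{>N}$. Then
\begin{equation}\label{mor}
\cM(w(t))\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\cB(w)-\mu\cP(u)
+2\mu\re\langle F(u),Au_{\le N}\rangle
+2\mu\re\langle P_{\le N}F(u),Aw\rangle\Big)dt.
\end{equation}
\end{lemma}

\begin{proof}
The function $z=P_{\le M}w$ belongs to $C^1_tH^k_x$ for all $k$, and
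\[
\frac d{dt}\cM(z)=2\im\langle z_t,Az\rangle
=\cB(z)-2\mu\re\langle P_{\le M}P_{>N}F(u),Az\rangle.
\]
We have $w\in C_tH^2_x$ and $F(u)\in C_tL_x^{2d/(d+4)}$. Also $u\in L^4_tW_x^{1,\ts}$,
by Theorem \ref{local} and Sobolev embedding. So we may integrate in time and let
$M\to\infty$. Finally, write
\[
\langle P_{>N}F(u),Aw\rangle=\langle F(u),Au\rangle-\langle F(u),Au_{\le N}\rangle
-\langle P_{\le N}F(u),Aw\rangle
\]
and use \eqref{ibp}.
\end{proof}

The Hessian of $|x|$ degenerates in the radial direction. The next lemma shows that
$\cB$ nevertheless controls the potential term for small functions.

\begin{lemma}[Weighted Sobolev inequality]\label{wsob}
For $h\in\dot H^2$ we have $\cB(h)\ge0$ and, uniformly in $R$,
\[
\cP(h)\lesssim\|\Delta h\|_2^{\frac8{d-4}}\,\cB(h).
\]
\end{lemma}

\begin{proof}
By density we may take $h\in C_c^\infty$. For $d\ge5$ the function $|x|^{-3}$ is
superharmonic, and $\Delta^2|x|=-(d-1)(d-3)|x|^{-3}$. So $\Delta^3a\ge0$, and we may
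discard the last term of $\cB$. The other terms of $\cB$, and $\cP$, are averages
over $z$ of the same expressions for the weight $|x-z|$. It therefore suffices to
treat the weight $r=|x|$. Writing $\nabla^\perp$ for the gradient tangential to the
spheres $S_r=\{|x|=r\}$, the form to be considered is
\[
\cB_0(h)=\int\Big(\frac4r\sum_l|\nabla^\perp h_l|^2
+\frac{d-1}{r^3}\big[(d-1)|\nabla^\perp h|^2+(d-7)|\partial_rh|^2\big]\Big)dx.
\]

\emph{Step 1: positivity.} Fix $r$ and take all norms in $L^2(S_r)$. Write
$Z=\nabla h=Z^0+Z'$, where the constant vector $Z^0$ is the mean of $Z$ on $S_r$.
Let the subscripts $r$ and $\perp$ denote radial and tangential components.
Poincar\'e's inequality on the sphere gives
\[
\|Z'\|^2\le D:=\frac{r^2}{d-1}\sum_l\|\nabla^\perp h_l\|^2.
\]
Also $\|Z^0_r\|=(d-1)^{-1/2}\|Z^0_\perp\|\le\frac12\|Z^0_\perp\|$. Therefore
$\|Z_r\|\le\|Z'_r\|+\frac12\|Z'_\perp\|+\frac12\|Z_\perp\|$, and the Cauchy--Schwarz
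inequality gives
\[
\|Z_r\|^2\le\tfrac32\big(D+\|Z_\perp\|^2\big).
\]
The integral over $S_r$ of the density of $\cB_0$ is thus at least
\[
\frac{d-1}{r^3}\big(4D+4\|Z_\perp\|^2-2\|Z_r\|^2\big)
\ge\frac{d-1}{r^3}\big(D+\|Z_\perp\|^2\big)\gtrsim\frac{D+\|Z\|^2}{r^3}.
\]
The Laplace--Beltrami operator of $S_r$ satisfies
$\Delta_{S_r}h=\sum_l(\nabla^\perp h_l)_l-\frac{d-1}r\partial_rh$, where the outer
subscript denotes the $l$-th component. We conclude that
\begin{equation}\label{B0}
\cB_0(h)\gtrsim\int\Big(\frac{|\Delta_{S_r}h|^2}r+\frac{|\nabla h|^2}{r^3}\Big)dx.
\end{equation}

\emph{Step 2: the potential term.} Let $m=\frac{2(d-1)}{d-4}$. Integrating along
rays,
\begin{equation}\label{trace}
\int_{S_r}|h|^m\le m\int|h|^{m-1}|\nabla h|\,dx
\le m\|h\|_\ts^{m-1}\|\nabla h\|_{\frac{2d}{d-2}}\lesssim\|\Delta h\|_2^m.
\end{equation}
Let $h^0(r)$ be the mean of $h$ on $S_r$. We apply the Gagliardo--Nirenberg
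inequality on the $(d-1)$-dimensional sphere, with interpolation parameter
$\frac{d-4}d<1$. It is scale invariant and gives
\[
\int_{S_r}|h-h^0|^\ts\lesssim\|h-h^0\|_{L^m(S_r)}^{\frac8{d-4}}
\|\Delta_{S_r}h\|_{L^2(S_r)}^2
\lesssim\|\Delta h\|_2^{\frac8{d-4}}\|\Delta_{S_r}h\|_{L^2(S_r)}^2.
\]
Divide by $r$, integrate, and use \eqref{B0}. This handles $h-h^0$.

For the mean, \eqref{trace} gives $|h^0(r)|\lesssim r^{-(d-4)/2}\|\Delta h\|_2$.
Integration by parts in $r$ and the Cauchy--Schwarz inequality yield
\[
\int_0^\infty|h^0|^\ts r^{d-2}dr
\lesssim\int_0^\infty|h^0|^{\frac8{d-4}}|\partial_rh^0|^2r^d\,dr
\lesssim\|\Delta h\|_2^{\frac8{d-4}}\int\frac{|\nabla h|^2}{r^3}\,dx.
\]
By \eqref{B0} again,
$\int r^{-1}|h|^\ts dx\lesssim\|\Delta h\|_2^{8/(d-4)}\cB_0(h)$, as required.
\end{proof}

\begin{proposition}[Coercivity]\label{coercive}
Let $\cK\subset\dot H^2\setminus\{0\}$ be compact. If $\mu=1$, assume that
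$\max_\cK\Lambda<K_W$. Then there are $R\ge1$ and $c,\eta>0$ such that
\[
\cB(w)-\mu\cP(w)\ge c\,\cP(w)
\]
whenever $\|w-g_{N,x_0}f\|_{\dot H^2}\le\eta$ for some $f\in\cK$, $N\ge1$ and
$x_0\in\R^d$.
\end{proposition}

\begin{proof}
For $\mu=-1$ this follows from $\cB\ge0$. Let $\mu=1$. By Lemma \ref{aniso} and
compactness, there are $c,c_1>0$ such that
\begin{equation}\label{gap}
\min_eY_e(f)-(1+c)\|f\|_\ts^\ts\ge c_1\qquad(f\in\cK).
\end{equation}
Below, implicit constants do not depend on $\eta$, $\rho$, $R$, $N$ or $x_0$. Cover
$\cK$ by finitely many balls of radius $\eta\le1$ with centers in $C_c^\infty$. Let
these centers be supported in $\{|x|\le\rho\}$, where $\rho=\rho(\eta)$. Since
$N\ge1$, we can write $w=\psi+h$ with
\[
\|\psi-g_{N,x_0}f\|_{\dot H^2}\le\eta,\qquad\|h\|_{\dot H^2}\le2\eta,\qquad
\operatorname{supp}\psi\subset\Omega:=\{|x-x_0|\le\rho\}.
\]
Take $R\ge2\rho$ and put $\ell=R+|x_0|$. On $\Omega$, \eqref{weight} gives
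$|\nabla^ka|\lesssim\ell^{1-k}$ and $\nabla^2a=\nabla^2a(x_0)+O(\rho\ell^{-2})$. Also
$\ell^{-1}\le\frac\rho R|x-x_0|^{-1}$ on $\Omega$. The differences $\cB(w)-\cB(h)$ and
$\cP(w)-\cP(h)$ are integrals over $\Omega$. The inequalities of Hardy and Sobolev
therefore give
\begin{align*}
\cB(w)&=\cB(h)+4a_{jk}(x_0)\int\psi_{jl}\bar\psi_{kl}\,dx
+O\big(\ell^{-1}(\eta+\rho/R)\big),\\
\cP(w)&=\cP(h)+\frac4d\Delta a(x_0)\|\psi\|_\ts^\ts+O\big(\ell^{-1}(\eta+\rho/R)\big).
\end{align*}
With $e=e(z)=\frac{x_0-z}{|x_0-z|}$, we have
\[
\nabla^2a(x_0)=\int\frac{\mathrm{Id}-e\otimes e}{|x_0-z|}\,\varphi_R(z)\,dz,\qquad
\Delta a(x_0)=\int\frac{d-1}{|x_0-z|}\,\varphi_R(z)\,dz.
\]
Hence
\[
4a_{jk}(x_0)\int\psi_{jl}\bar\psi_{kl}\,dx
=\frac{4(d-1)}d\int\frac{Y_{e(z)}(\psi)}{|x_0-z|}\,\varphi_R(z)\,dz
\ge\frac4d\Delta a(x_0)\min_eY_e(\psi).
\]
Using \eqref{gap} and $\Delta a(x_0)\sim\ell^{-1}$, we obtain for some $c_2>0$
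\[
\cB(w)-(1+c)\cP(w)\ge\big[\cB(h)-(1+c)\cP(h)\big]
+\ell^{-1}\big(c_2-C\eta-C\rho/R\big).
\]
For small $\eta$ the bracket is nonnegative by Lemma \ref{wsob}. Fix such an $\eta$
with $C\eta\le c_2/2$, and then take $R$ large.
\end{proof}

\section{Kill the enemies}

\begin{theorem}[Rigidity]\label{rigid}
Let $d\ge5$. There is no global almost periodic solution with $N(t)\ge1$ such that
either $\mu=-1$, or $\mu=1$ and $\max_\cK\Lambda<K_W$.
\end{theorem}

Suppose that $u$ is such a solution, and fix the weight $a$ given by Proposition
\ref{coercive}. By \eqref{lowsmall}, that proposition applies to $u(t)$ and to
$u_{>N}(t)$ for all $t$ and all $N\le N_0$. It also applies to their spatial
translates, with the same constants. We first improve on Proposition \ref{decay} in
low dimensions.

\begin{lemma}[Truncated Morawetz inequality]\label{trunc}
Let $5\le d\le7$ and $0<b\le1$. Assume that
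\begin{equation}\label{Hb}
\|u_N\|_{L^\infty_tL^2_x}\lesssim N^{-\frac12-b}\qquad(N\le1).
\end{equation}
Then for every $z\in\R^d$ and every interval $J$ of length $T\ge1$,
\[
\int_J\int_{\R^d}\frac{|u(t,x)|^\ts}{1+|x-z|}\,dx\,dt\lesssim T^\gamma,\qquad
\gamma:=\frac{4b}{d+1+2b}.
\]
\end{lemma}

\begin{proof}
By translation we may take $z=0$. Let $N\le\min\{1,N_0\}$ and $w=u_{>N}$. For each
$\varepsilon>0$ we have the elementary inequalities
\begin{align*}
|\cP(u)-\cP(w)|&\le\varepsilon\cP(u)+C_\varepsilon\cP(u_{\le N}),\\
|\langle F(u),Au_{\le N}\rangle|&\le\|F(u)\|_1\|\nabla u_{\le N}\|_\infty
+\varepsilon\cP(u)+C_\varepsilon\cP(u_{\le N}).
\end{align*}
Insert these in \eqref{mor} and take $\varepsilon$ small. By Proposition
\ref{coercive}, \eqref{half} and $F(u)\in L^\infty_tL^1_x$,
\[
\int_J\cP(u)\,dt\lesssim\sup_t\|w\|_{\dot H^{1/2}}^2
+T\sup_t\Big(\|\nabla u_{\le N}\|_\infty
+\|P_{\le N}F(u)\|_{\dot H^{1/2}}\|w\|_{\dot H^{1/2}}+\cP(u_{\le N})\Big).
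\]
By \eqref{Hb} and Bernstein's inequality,
\[
\|w\|_{\dot H^{1/2}}\lesssim N^{-b},\qquad
\|\nabla u_{\le N}\|_\infty\lesssim N^{\frac{d+1}2-b},\qquad
\|P_{\le N}F(u)\|_{\dot H^{1/2}}\lesssim N^{\frac{d+1}2}.
\]
By \eqref{Wdecay}, $\|u_{\le N}\|_\infty\lesssim N^{d-4}$ and
$\|u_{\le N}\|_\ts\lesssim N^{(d-4)/2}$. Splitting the integral at $|x|=1/N$, we get
$\cP(u_{\le N})\lesssim N^{d+1}$. Altogether,
\[
\int_J\cP(u)\,dt\lesssim N^{-2b}+TN^{\frac{d+1}2-b}.
\]
Choose $N$ so that $N^{\frac{d+1}2+b}\sim T^{-1}$.
\end{proof}

\begin{proposition}[Improved decay]\label{improved}
For every $d\ge5$, we have $\|u_N\|_{L^\infty_tL^2_x}\lesssim N^{-7/16}$ for $N\le1$.
\end{proposition}

\begin{proof}
For $d\ge8$ this is contained in \eqref{Wdecay}. Let $5\le d\le7$. We claim that
\eqref{Hb}, for any $0<b\le1$, implies
\begin{equation}\label{gain}
\|u_N\|_{L^\infty_tL^2_x}\lesssim N^{-\frac12-(b-\frac18)}\qquad(N\le1).
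\end{equation}
By \eqref{Wdecay}, \eqref{Hb} holds with $b=1$. Eight applications of the claim then
give \eqref{Hb} for every $b>0$. One more, with $b=\frac1{16}$, proves the
proposition.

To prove \eqref{gain}, let $\theta=\frac{15}{4d}$ and define $q$ by
$p=\theta\,\ts+(1-\theta)q$. Since $\theta<\frac4d$, we have $\frac d{d-4}<q<\ts$.
So $u\in L^\infty_tL^q_x$ by Proposition \ref{decay}. H\"older's inequality and Lemma
\ref{trunc} give, for $|J|=T\ge1$ and all $z$,
\begin{equation}\label{occupation}
\int_J\int\frac{|F(u(t,x))|}{(1+|x-z|)^\theta}\,dx\,dt\lesssim T^{\gamma\theta+1-\theta}.
\end{equation}
Let $N\le1$. Split \eqref{double} into the regions
$\lambda\le1+N^4(t-s)<2\lambda$, where $\lambda=1,2,4,\dots$. In such a region, $s$
and $t$ each lie in an interval of length $T=2\lambda N^{-4}$. By \eqref{kernel}, the
kernel of $P_N^2e^{i(t-s)\Delta^2}$ satisfies
\[
|K_N(t-s,x-z)|\lesssim N^d\lambda^{-\frac d2}\Big(\frac\lambda{N(1+|x-z|)}\Big)^\theta.
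\]
We integrate first in $(t,x)$, using \eqref{occupation}. Then we integrate in
$(s,z)$, using $F(u)\in L^\infty_tL^1_x$. This gives
\[
\|u_N(t_0)\|_2^2\lesssim\sum_\lambda N^{d-\theta}\lambda^{\theta-\frac d2}
(\lambda N^{-4})^{2-\theta+\gamma\theta}
=N^{d-8+3\theta-4\gamma\theta}\sum_\lambda\lambda^{2-\frac d2+\gamma\theta}.
\]
Now $\theta\le\frac34$ and $\gamma\le\min\{\frac12,\frac{2b}3\}$. So
$\gamma\theta\le\frac38<\frac d2-2$, and the sum converges. Moreover
$4\gamma\theta\le2b$ and $d+3\theta\ge\frac{29}4$. The exponent of $N$ is thus at
least $-\frac34-2b$, which is \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Proposition \ref{improved} gives
\begin{equation}\label{tail}
\sup_t\|u_{\le M}(t)\|_{\dot H^{1/2}}\lesssim M^{\frac1{16}}\qquad(M\le1).
\end{equation}
In particular $u\in L^\infty_t\dot H^{1/2}_x$, so $\cM(u(t))$ is bounded by
\eqref{half}. Let $N\to0$ in \eqref{mor}. The last two terms there vanish in the
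limit by dominated convergence, because $u_{\le N}\to0$ in $L^4_tW^{1,\ts}_x$ and
$P_{\le N}F(u(t))\to0$ in $L^{2d/(d+4)}$. With Proposition \ref{coercive}, we obtain
\begin{equation}\label{final}
c\int_{t_1}^{t_2}\cP(u(t))\,dt\le\cM(u(t_2))-\cM(u(t_1))\lesssim1\qquad(t_1<t_2).
\end{equation}
Since $\cK$ is compact and $N(t)\ge1$, a fixed amount of the $L^\ts$ norm of $u(t)$
lies within a fixed distance of $x(t)$. Hence
\[
\cP(u(t))\gtrsim(1+|x(t)|)^{-1}.
\]

\emph{Case I: $N(t)$ is bounded on $[0,\infty)$ or on $(-\infty,0]$.} On that
half-line, Lemma \ref{const} gives $|x(t)|\lesssim1+|t|$. So
$\cP(u(t))\gtrsim(1+|t|)^{-1}$ there, and this contradicts \eqref{final}.

\emph{Case II: $N(t)$ is unbounded on both half-lines.} Since $N(t)$ is locally
bounded, there are $t_n^\pm\to\pm\infty$ with $N(t_n^\pm)\to\infty$. For
$M\le1\le M'$, \eqref{tail} gives
\[
\|u(t_n^\pm)\|_{\dot H^{1/2}}\lesssim M^{\frac1{16}}
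+M^{-\frac32}\|\Delta u_{\le M'}(t_n^\pm)\|_2+(M')^{-\frac32}.
\]
By compactness of $\cK$, the middle term tends to zero as $n\to\infty$. As $M$ and
$M'$ are arbitrary, $u(t_n^\pm)\to0$ in $\dot H^{1/2}$, so $\cM(u(t_n^\pm))\to0$. Now
\eqref{final} gives $\int_\R\cP(u)\,dt=0$. Thus $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{defoc}]
For $\mu=1$, let $\cC=\{f:\Lambda(f)\le\Lambda_*\}$. For $\mu=-1$, let
$\cC=\{f:\|\Delta f\|_2^2\le2E(u_0)\}$; by conservation of energy the solution stays
in this set. In both cases $\cC$ is bounded, weakly closed, and invariant under $G$
and $e^{it\Delta^2}$. By Theorems \ref{reduction} and \ref{rigid}, the scattering
size is bounded over all solutions with values in $\cC$. In the defocusing case,
global existence and scattering then follow from Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{corE} and \ref{corK}]
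Assume \eqref{below}. By Lemma \ref{trap}(2), $\Lambda(u_0)\le K_W$. By Lemma
\ref{trap}(1), whenever $\Lambda(u(t))\le K_W$ we in fact have
$\Lambda(u(t))\le\frac{E(u_0)}{E(W)}K_W<K_W$. By continuity this bound holds
throughout the lifespan. Theorems \ref{main} and \ref{local} now give Corollary
\ref{corE}.

In Corollary \ref{corK}, it suffices to bound $\Lambda_*$ by a constant smaller than
$K_W$ that depends only on $E_*$ and $d$. In case (1) this is Lemma \ref{trap}(3),
and in case (2) it is \eqref{equiv}. In case (3), the real symmetric matrix
$\int|\xi|^2\xi_j\xi_k|\hat u|^2d\xi$ commutes with an irreducible group, so it is
scalar. Then $\Lambda(u(t))=\|\Delta u(t)\|_2^2\le E_*^2$.
\end{proof}

\end{document}
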